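\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ham}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbf M}
\newcommand{\mc}{\mathcal}
\newcommand{\ve}{\varepsilon}
\newcommand{\Cl}{\mathrm{Cl}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Schatten thresholds for almost commuting matrices]{Sharp Schatten thresholds for almost commuting real, complex and quaternionic matrices}
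\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boersema, Loring and Ruiz showed that five almost commuting real symmetric matrices need not be close to commuting ones. We determine how small the commutators in such an example can be. Any $d$ self-adjoint operators on a real Hilbert space whose commutators have Hilbert--Schmidt norm at most $\delta$ are within $C_d\sqrt\delta$, in operator norm, of commuting self-adjoint operators. Over the complex numbers and the quaternions the same holds with the trace norm. No larger Schatten exponent works for $d\ge5$ in the real case, or for $d\geq 3$ in the other two. For these $d$, and $n\times n$ contractions with commutators of operator norm at most $\delta$, the worst distance to a commuting tuple has exact order $\min(1,n^{1/4}\sqrt\delta)$ over $\R$ and $\min(1,\sqrt{n\delta})$ over $\C$ and $\Ham$.
\end{abstract}

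\maketitle

\section{Introduction and Preliminaries}

Let $\F$ be $\R$, $\C$ or $\Ham$. A \emph{$d$-tuple} will mean a list $H=(H_1,\dots,H_d)$ of bounded self-adjoint operators on a separable Hilbert space over $\F$, of finite or infinite dimension. We write $\|\cdot\|_q$ for the unnormalized Schatten norm and $\|\cdot\|=\|\cdot\|_\infty$ for the operator norm, and we set
$$\delta_q(H)=\max_{i,j}\|[H_i,H_j]\|_q,\qquad \dist(H)=\inf_K\max_i\|H_i-K_i\|,$$
where $K$ runs over the commuting $d$-tuples on the same space.

For pairs of contractive matrices, $\dist(H)$ tends to zero with $\delta_\infty(H)$, uniformly in the size. This is due to Lin \cite{Lin} over $\C$ and to Loring and S{\o}rensen \cite{LS} over $\R$ and $\Ham$. Kachkovskiy and Safarov \cite{KS} found the optimal rate $\delta_\infty^{1/2}$ for complex pairs. The statement fails for triples over $\C$ (\cite{V}, \cite{Dav}) and over $\Ham$ (see \cite{HL}). Enders and Shulman \cite{ES} have determined the finite-dimensional compact metrizable spaces for which the corresponding complex lifting problem is always solvable.

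The main theorem of Boersema, Loring and Ruiz (Section~6 of \cite{BLR}) produces unital $*$-homomorphisms
\begin{equation}\label{eq:phi}
\phi\colon C(S^k,\R)\to \prod_{n}\M_{m(n)}(\F)\Big/\bigoplus_n \M_{m(n)}(\F)
\end{equation}
with no lift to the product, starting at $k=4$ for $\F=\R$ and $k=2$ for $\F=\Ham$. Hence Lin's theorem fails for five real matrices. Their homomorphisms come from the universal coefficient theorem, and carry no information about the sizes $m(n)$ or the rate at which the commutators decay. We find the best possible rate, and we prove that below it every obstruction disappears, for any number of matrices. Throughout,
$$p=2\ \text{ if }\F=\R,\qquad\qquad p=1\ \text{ if }\F=\C\text{ or }\Ham.$$

\begin{thm}\label{t:main}
For every $d$ there is a constant $C_d$ such that every $d$-tuple over $\F$ satisfies
$$\dist(H)\le C_d\,\delta_p(H)^{1/2}.$$
If $d\ge 2p+1$, this is false with any $q>p$ in place of $p$, even for matrices.
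\end{thm}

No index hypothesis is made, even in infinite dimensions. The exponent $1/2$ is forced by scaling. The theorem of \cite{BLR} now takes the following sharp form.

\begin{thm}\label{t:lift}
\begin{enumerate}
\item For any $k$, a unital $*$-homomorphism \eqref{eq:phi} lifts if and only if the images of the coordinate functions are represented by tuples $H^{(n)}$ with $\delta_p(H^{(n)})\to0$. In particular it lifts if $\delta_\infty(H^{(n)})=o(m(n)^{-1/p})$. The same holds with any nonempty compact subset of $\R^d$ in place of $S^k$.
\item For every $k\ge2p$ and every sequence $m(n)\to\infty$, there is a unital $*$-homomorphism \eqref{eq:phi} with no lift that is represented by tuples with $\delta_\infty(H^{(n)})=O(m(n)^{-1/p})$. For these, $\delta_p$ is bounded and $\delta_q\to0$ for all $q>p$.
\end{enumerate}
\end{thm}

\begin{corol}\label{c:size}
Let $d\ge2p+1$ and $n\ge2$. The following hold up to factors depending only on $d$.
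\begin{enumerate}
\item The supremum of $\dist(H)$ over $d$-tuples of contractions in $\M_n(\F)$ with $\delta_\infty(H)\le\delta$ is $\min(1,n^{1/(2p)}\delta^{1/2})$.
\item For $1\le q\le\infty$, the best constant in $\dist(H)\le C\delta_q(H)^{1/2}$ on $\M_n(\F)$ is $\max(1,n^{1/(2p)-1/(2q)})$.
\end{enumerate}
\end{corol}

Thus the smallest real counterexamples with commutators of norm $\delta$ have size of order $\delta^{-2}$, against $\delta^{-1}$ over $\C$ and $\Ham$. The closest earlier estimate that we know is that of Pearcy and Shields \cite{PS}, of order $\sqrt{n\delta}$ for a pair of complex matrices one of which is self-adjoint. Work on the \emph{normalized} Hilbert--Schmidt norm (see \cite{BK} and its references) measures the distance in that norm as well, and gives no dimension-free control in operator norm. The link between Schatten exponents and dimensions of spheres goes back to Douglas and Voiculescu \cite{DV}, in the setting of extensions.

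In Section~2 we replace a tuple by a projection on a lattice, an idea found in \cite{Ha}, \cite{HL} and \cite{Ki}. The class of such a projection in a Roe algebra is known to obstruct localized bases \cite{LT}. We use a smaller algebra that remembers local ranks, and prove a cancellation theorem there. The plan of absorbing a small summand in a large trivial one is familiar from Gong and Lin \cite{GL}. In Section~3, Kasparov's dual Dirac element reduces the problem to opening a gap in the spectral localizer (see \cite{Lo}) over the codimension $2p$ skeleton of a cubical grid. Sections~4 and~5 open this gap after a random translation of the grid, as in the deformation theorem of Federer and Fleming \cite{FF}. The real case uses Cwikel's method \cite{Cw}, in a form close to that of Rumin and Frank (see \cite{Fr}). The trace class case lies at the endpoint where that method fails, and needs a different argument. Section~6 contains the examples and Section~7 concludes. The proof does not give a numerical value for $C_d$.

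As in \cite{BLR}, real $C^*$-algebras are called $R^*$-algebras. Ranks are taken over $\F$ and may be infinite. In estimates we freely complexify the underlying real Hilbert space, which changes Schatten norms by a bounded factor. The letter $C$ denotes constants depending only on $d$, and $O(t)$ is an operator of norm at most $Ct$. We write $\{A,B\}=AB+BA$. The graded real Clifford algebra $\Cl$ is generated by odd anticommuting self-adjoint unitaries $\gamma_1,\dots,\gamma_d$, and acts on itself. We omit the tensor sign in $H_i\otimes\gamma_j$. In Sections~2--5 we assume $d\ge4$, as we may by appending zeros to a tuple.

\section{The Lattice Picture of a Tuple}

Fix a sequence of $d$-tuples $H^{(n)}$ with $\delta_\infty(H^{(n)})\le1$, acting on nonzero closed subspaces of $\mc L=\ell^2(\N,\F)$. All constructions are made for each $n$, with bounds independent of $n$, and we suppress this index.

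Give $\Z^d$ the maximum norm, and let $X_1,\dots,X_d$ be the coordinate operators on $\ell^2(\Z^d,\mc L)$. An operator $T$ on this space has \emph{propagation} at most $r$ if its entries $T_{xy}$ vanish for $|x-y|>r$. It is \emph{diagonal} if it has propagation $0$. Let $\mc R$ be the norm closure of the bounded sequences of operators with uniformly finite propagation. We write $\sim$ for Murray--von Neumann equivalence over $\mc R$, and identify $\mc L\oplus\mc L$ with $\mc L$ when forming direct sums.

A projection in $\mc R$ is \emph{trivial} if it is equivalent to a diagonal one. A projection that is block diagonal for a partition of $\Z^d$ into sets of uniformly bounded diameter is trivial, since each block can be moved to one site of its set.

\begin{lemma}\label{l:V}
There is an isometry $V$ into $\ell^2(\Z^d,\mc L)$, with range supported on finitely many sites for each $n$, such that $\|X_iV-VH_i\|\le C$ for all $i$.
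\end{lemma}

\begin{proof}
Take a smooth real function $\varphi$ supported in $[-1,1]$ with $\sum_{x\in\Z}\varphi(t-x)^2=1$. Then $V_j\xi=(\varphi(H_j-x)\xi)_{x\in\Z}$ is an isometry, and $\|X_jV_j-V_jH_j\|\le1$. By Poisson summation, the Fourier series of $V_j\xi$ at $\theta$ is
$$\sum_{l\in\Z}\hat\varphi(\theta+2\pi l)\,e^{i(\theta+2\pi l)H_j}\xi .$$
Since $\|[H_k,e^{i\omega H_j}]\|\le|\omega|$ and $\hat\varphi$ decays rapidly, $\|(1\otimes H_k)V_j-V_jH_k\|\le C$ for all $k$. Let $V$ be the composite of (amplifications of) $V_1,\dots,V_d$, that is, $(V\xi)(x)=\varphi(H_d-x_d)\cdots\varphi(H_1-x_1)\xi$.
\end{proof}

Put $P=VV^*$. Then $\|[X_i,P]\|\le C$, so $\theta\mapsto e^{i\theta\cdot X}Pe^{-i\theta\cdot X}$ is Lipschitz uniformly in $n$. Its Fej\'er means converge uniformly, and hence $P\in\mc R$.

\begin{lemma}\label{l:trivial}
If $P$ is trivial, then $\sup_n\dist(H^{(n)})<\infty$.
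\end{lemma}

\begin{proof}
Let $UU^*=P$ with $e=U^*U$ diagonal, and choose $U_0$ of finite propagation with $\|U-U_0\|\le1/4$. As $\|e-U_0^*PU_0\|<1$, the projection $e$ has finite support for each $n$. Let $T$ be the restriction of $V^*U_0$ to the range of $e$. It is within $1/4$ of the unitary $V^*U$, and $H_iT-TX_i$ is bounded uniformly in $n$. So is $[X_i,T^*T]$. Since $\|T^*T-1\|\le9/16$, the binomial series gives the same for $[X_i,(T^*T)^{-1/2}]$. With the unitary $W=T(T^*T)^{-1/2}$, the commuting operators $WX_iW^*$ are therefore at uniformly bounded distance from the $H_i$.
\end{proof}

For $L\in\N$, let $m_L(y)$ be the rank of the spectral projection of $P_{yy}$ for $(1/L,\infty)$. Let $\mc I$ be the closure of the set of diagonal $f\in\mc R$ for which there is an $L$, independent of $n$, with
\begin{equation}\label{eq:rank}
\rank f(x)\le L\sum_{|y-x|\le L}m_L(y)\qquad(x\in\Z^d).
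\end{equation}
This is a translation invariant ideal in the algebra of diagonal elements. Every projection in $\mc I$ satisfies \eqref{eq:rank} for some $L$, being at distance less than $1$ from an element that does. Taking joins of support and range projections shows that the projections of $\mc I$ form an approximate unit.

Let $\mc A\subset\mc R$ be the closed span of the products $fu_g$, where $f\in\mc I$ and $u_g$ is translation by $g\in\Z^d$. The expectation onto the diagonal shows that $\mc A=\mc I\rtimes\Z^d$. Because $P_{xy}P_{xy}^*\le P_{xx}$, the entry $P_{xy}$ is within $L^{-1/2}$ of an operator of rank at most $m_L(x)$. So the Fej\'er means of $P$ lie in $\mc A$, and $P\in\mc A$.

\begin{thm}\label{t:cancel}
If $[P]$ is in the image of $K_0(\mc I)\to K_0(\mc A)$, then $P$ is trivial.
\end{thm}

\begin{proof}
The projections of $\mc I$ form an approximate unit for $\mc A$. The hypothesis therefore gives projections $e,e'\in\mc I$ and a partial isometry $U$ over $\mc R$ with
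$$U^*U=P\oplus e,\qquad UU^*=e'.$$
Fix $L$ such that $e$ satisfies \eqref{eq:rank}, and regard $m=m_L$ as a measure on $\Z^d$. Let $\ve>0$ be small in terms of $L$. Choose $P_0$ and $U_0=e'U_0$ within $\ve$ of $P$ and $U$, with propagation at most some $r\ge L$. Finally let $R\ge2r$ be an integer, large in terms of $d$, $L$ and $r$.

\emph{Step 1: a partition with light walls.} Tile $\Z^d$ by the cubes $q_z=Rz+[0,R)^d$. If $0<m(q)<\infty$, let $\nu_q$ be the normalized restriction of $m$ to the cube $q$. If $m(q)=\infty$, let $\nu_q$ be the unit mass at a site of $q$ where $m$ is infinite. If $m(q)=0$, let $\nu_q=0$. For $t_z\in\{1,\dots,R\}$ put
$$B_z=\{x:d(x,q_z)\le t_z\},\qquad S_z=\{x:|d(x,q_z)-t_z|\le2r\}.$$
The shell $S_z$ can meet $q_{z'}$ only if $|z-z'|\le2$, and a given site lies in $S_z$ for at most $4r+1$ values of $t_z$. By averaging, we can choose each $t_z$ so that $\sum_q\nu_q(S_z)\le5^d(4r+1)/R$. Then $S=\bigcup_zS_z$ satisfies
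$$\nu_q(S)\le\kappa:=25^d(4r+1)/R\le 1/2\qquad\text{for every }q.$$

Call two sites equivalent if they lie in the same sets $B_z$, and call the classes \emph{pieces}. A piece has diameter at most $3R$, and each cube meets at most $2^{3^d}$ pieces. For a piece $c$, let $\Omega_c$ be the set of sites whose $r$-ball lies in $c$, and let $\Omega=\bigcup_c\Omega_c$. If $x\notin\Omega$, the whole $r$-ball about $x$ lies in $S$. Write $e=e_0+e_1$, where $e_1$ is the part of $e$ over $\Omega$.

\emph{Step 2: a large trivial summand of $P$.} For each piece there is a closed subspace $W_c\subset\ell^2(\Omega_c,\mc L)$ with
$$\dim W_c\ge m(\Omega_c)/(2L),\qquad \langle P\xi,\xi\rangle\ge\|\xi\|^2/(2L)\quad(\xi\in W_c).$$
If $m(\Omega_c)=\infty$, use the spectral subspace at one site of infinite mass. Otherwise compress $P$ to the sum of the spectral subspaces defining $m(y)$, $y\in\Omega_c$. The compression is a positive contraction on a space of dimension $m(\Omega_c)$, with trace at least $m(\Omega_c)/L$. So at least $m(\Omega_c)/(2L)$ of its eigenvalues are at least $1/(2L)$.

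Let $\Pi$ be the projection onto $\bigoplus_cW_c$. The operator $\Pi P_0\Pi$ is block diagonal for the pieces, so
$$\Pi P\Pi\ge\big(1/(2L)-2\ve\big)\Pi\ge\Pi/(4L).$$
Hence the range projection $P_1\le P$ of $P\Pi$ belongs to $\mc R$, and $P_1\sim\Pi$.

\emph{Step 3: $e_0$ is equivalent to a block diagonal projection $\Pi_0\le\Pi$.} Given a cube $q$, let $q^*$ have the largest mass among the $3^d$ cubes equal or adjacent to $q$. If $m(q^*)=0$, then $e_0$ vanishes over $q$. Otherwise assign to $q$ a piece $c$ with $\nu_{q^*}(\Omega_c)\ge2^{-3^d-1}$. If $m(q^*)=\infty$, then $W_c$ is infinite-dimensional. If $m(q^*)<\infty$, then \eqref{eq:rank} and Step~1 give
$$\sum_{x\in q}\rank e_0(x)\le L(2L+1)^d\,3^d\kappa\,m(q^*)\le CL^{d+2}\kappa\dim W_c .$$
Each piece is assigned to at most $5^d$ cubes. For large $R$ we can therefore embed the ranges of $e_0$ over the cubes, mutually orthogonally, in their assigned spaces $W_c$. This embedding has propagation at most $CR$.

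\emph{Step 4: $(P-P_1)\oplus e_0$ is trivial.} By Step~2, the operator $\Theta=U(\Pi\oplus e_1)$ is bounded below by $(4L)^{-1/2}$ on the range of $\Pi\oplus e_1$. It is within $\ve$ of $\Theta_0=U_0(\Pi\oplus e_1)$, which is block diagonal by the definition of $\Omega_c$. For small $\ve$, the range projections $f,f_0\le e'$ of $\Theta,\Theta_0$ lie in $\mc R$ and satisfy $\|f-f_0\|<1$. Since $U^*fU=P_1\oplus e_1$, we get
$$(P-P_1)\oplus e_0\sim e'-f\sim e'-f_0 .$$

Combining the steps,
$$P\sim(P-P_1)\oplus\Pi\sim(P-P_1)\oplus e_0\oplus(\Pi-\Pi_0)\sim(e'-f_0)\oplus(\Pi-\Pi_0).$$
The last projection is block diagonal, hence trivial.
\end{proof}

\section{The Localizer and $K$-Theory}

The \emph{localizer} of a tuple $H$ at $\lambda\in\R^d$ is $D_\lambda=\sum_i\gamma_i(H_i-\lambda_i)$. By a \emph{face} we mean a closed face of the tiling of $\R^d$ by unit cubes with integer vertices. Let $Z_j$ be the union of the faces of codimension at least $j$, so that $Z_j$ consists of the points with at least $j$ integer coordinates.

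\begin{defin}
A \emph{system of masses} for $H$, with constant $a$, assigns to each face $\sigma\subset Z_{2p}$ an odd self-adjoint unitary $S_\sigma$, in the tensor product of the $\F$-linear operators with $\Cl$, such that
\begin{enumerate}
\item[(i)] $\{S_\sigma,S_\tau\}\ge-1/(d+1)$ whenever $\tau\subset\sigma$;
\item[(ii)] $\{S_\sigma,D_\lambda\}\ge-a$ whenever $\lambda\in\sigma$.
\end{enumerate}
\end{defin}

This section proves the following criterion.

\begin{thm}\label{t:mass}
If $\delta_\infty(H)\le1$ and $H$ has a system of masses with constant $a$, then $\dist(H)$ is bounded in terms of $d$ and $a$.
\end{thm}

It suffices to show that $\sup_n\dist(H^{(n)})<\infty$ for every sequence of such tuples. We fix a sequence and keep the notation of Section~2. The next lemma is the source of the difference between the three scalar fields.

\begin{lemma}\label{l:KI}
$K_{-j}(\mc I)=0$ for $1\le j<2p$.
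\end{lemma}

\begin{proof}
By continuity of $K$-theory, it is enough to treat the corners $e\mc Ie$ for projections $e\in\mc I$. Such a corner is a product of algebras of all bounded operators on Hilbert spaces over $\F$. The product of the infinite-dimensional factors has zero $K$-theory, by the Eilenberg swindle. What remains is $N\otimes\F$, with $N=\prod_y\M_{r(y)}(\R)$.

Unitary matrices over $\C$ and $\Ham$ have skew-adjoint logarithms of norm at most $\pi$. So $K_j(N\otimes\C)=0$ for odd $j$, which settles $\F=\C$, and $K_5(N)=K_1(N\otimes\Ham)=0$. For even $j$, the group $K_j(N\otimes\C)$ embeds in $\prod_yK_j(\C)$ by taking ranks. Now use the natural exact sequence (Theorem~2.1 of \cite{Sch})
$$K_{j-1}(N)\xrightarrow{\chi}K_j(N)\xrightarrow{c}K_j(N\otimes\C),\qquad\chi^3=0,$$
which passes to nonseparable algebras by direct limits. The map $c$ is zero for odd $j$. It is also zero for $j=2,6$, since $K_2(\R)$ and $K_6(\R)$ are torsion groups. From $K_5(N)=0$ we get $K_6(N)=K_7(N)=0$, which settles $\F=\R$. Finally $K_{-1}(N\otimes\Ham)=K_3(N)=\chi^3K_0(N)=0$.
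\end{proof}

We use graded $K$-theory $K_0(E)=KK(\R,E)$ for algebras $E=B\otimes\Cl$ with $B$ ungraded, so that $K_0(E)\cong K_{-d}(B)$. For nonseparable algebras, groups and classes are defined by direct limits over separable subalgebras. Suppose $e$ is an even projection and $T=eTe$ is an odd self-adjoint element, both multipliers of $E$, with $T^2-e\in E$. Then the cycle $(eE,T)$ defines a class $[e,T]\in K_0(E)$. It depends only on $T$ modulo $E$, and it vanishes if $T^2=e$.

For a $\Z^d$-invariant locally closed set $Y\subset\R^d$, put
$$\mc B(Y)=\big((C_0(Y)\otimes\mc I)\rtimes\Z^d\big)\otimes\Cl,$$
with the diagonal translation action. Let $\gamma(u)=\sum_iu_i\gamma_i$ and $b(t)=\frac2\pi\arctan t$. By a theorem of Kasparov, the Bott cycle $(C_0(\R^d)\otimes\Cl,\,b(\gamma))$ is invertible in real $\Z^d$-equivariant $KK$-theory. (It is the dual Dirac element, and the gamma element of $\R^d$ is $1$. See Section~5 of \cite{K80} and Sections~4 and~5 of \cite{K88}.) Descent gives an isomorphism
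\begin{equation}\label{eq:bott}
\beta\colon K_0(\mc A)\to K_0(\mc B(\R^d)),\qquad\beta[e]=[e,e\,b(\gamma)e].
\end{equation}
Without the group, the same formula gives the Bott isomorphism from $K_0(\mc I)$ to $K_0(C_0(\R^d)\otimes\mc I\otimes\Cl)$.

Let $Z=Z_{2p}$. Let $\mc U$ be the algebra of bounded uniformly continuous functions on $Z$ with values in the bounded sequences of operators on $\ell^2(\Z^d,\mc L)$, tensored with $\Cl$. We map $\mc B(Z)$ to $\mc U$ by sending $(h\otimes f)u_g$ to the function $\lambda\mapsto h(X-\lambda)fu_g$. Since $x-Z=Z$ for $x\in\Z^d$, this map is defined and is faithful on $C_0(Z)\otimes\mc I$. It intertwines the canonical expectation with the diagonal one, so it is faithful. We regard it as an inclusion.

\begin{lemma}\label{l:her}
$\mc B(Z)\,\mc U\,\mc B(Z)\subset\mc B(Z)$.
\end{lemma}

\begin{proof}
It suffices to consider $T(\lambda)=h(X-\lambda)fU(\lambda)h'(X-\lambda)$, with $h,h'$ of compact support, $f\in\mc I$ and $U\in\mc U$. For $u\in Z$, define a diagonal operator by $f_g(u)(x)=T(x-u)_{x,x-g}$. It lies in $\mc I\otimes\Cl$, because it has $f$ as a left factor. The function $f_g$ is norm continuous, by uniform continuity of $T$. It has compact support, and it is zero for all but finitely many $g$. Thus $T=\sum_gf_gu_g\in\mc B(Z)$.
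\end{proof}

\begin{lemma}\label{l:restrict}
The restriction of $\beta[P]$ to $K_0(\mc B(Z))$ is zero.
\end{lemma}

\begin{proof}
Give the value $S_\sigma$ to the barycenter of $\sigma$, and extend affinely over the barycentric subdivision of $Z$. This gives a uniformly continuous family $M_\lambda=\sum t_\sigma S_\sigma$, where each sum is a convex combination over a chain of at most $d+1$ faces. By (i) and (ii),
$$M_\lambda^2\ge\frac1{2d+2},\qquad\{M_\lambda,D_\lambda\}\ge-a-2\sqrt d .$$
So for a large constant $t$, the operator $\tilde D_\lambda=D_\lambda+tM_\lambda$ satisfies $\tilde D_\lambda^2\ge1$ on $Z$.

Put $\mc D_\lambda=\gamma(X-\lambda)$. The class in question is $[P,Pb(\mc D)P]$. By Lemma~\ref{l:V}, the function $\Delta=(\mc DV-V\tilde D)V^*$ belongs to $\mc U$. Complexify, and for real $s\ne0$ set
$$\rho_s=V(\tilde D+is)^{-1}V^*\in\mc U,\qquad w_s=P(\mc D+is)^{-1}\in\mc B(Z).$$
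From $(\mc D+is)\rho_s=P+\Delta\rho_s$ we obtain $\rho_s=w_s(P+\Delta\rho_s)$. Hence $\rho_s=\rho_{-s}^*$ lies in $\mc U\mc B(Z)$. By Lemma~\ref{l:her}, the difference $\rho_s-w_sP=w_s\Delta\rho_s$ lies in $\mc B(Z)$, and its norm is at most $\|\Delta\|s^{-2}$. Since $b(x)=\frac1\pi\int_{|s|\ge1}(x+is)^{-1}ds$ as a symmetric integral,
$$Vb(\tilde D)V^*-Pb(\mc D)P\in\mc B(Z).$$
Also $\rho_s\in\mc B(Z)$, so $Vh(\tilde D)V^*\in\mc B(Z)$ for all $h\in C_0(\R)$. Outside $(-1,1)$, the function $\sgn-\,b$ agrees with such an $h$. Thus $Pb(\mc D)P$ is congruent modulo $\mc B(Z)$ to the real odd element $V\sgn(\tilde D)V^*$, whose square is $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mass}]
The set $Z_j\setminus Z_{j+1}$ is a disjoint union of finitely many free orbits of open cubes of dimension $d-j$. So $\mc B(Z_j\setminus Z_{j+1})$ is a finite sum of stabilizations of $C_0(\R^{d-j})\otimes\mc I\otimes\Cl$, and its $K_0$-group is a sum of copies of $K_{-j}(\mc I)$. By Lemma~\ref{l:KI} and half-exactness, restriction from $K_0(\mc B(Z_1))$ to $K_0(\mc B(Z))$ is injective. By Lemma~\ref{l:restrict}, $\beta[P]$ therefore comes from the ideal $\mc B(\R^d\setminus Z_1)$.

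This ideal has $C_0((0,1)^d)\otimes\mc I\otimes\Cl$ as a full corner, so $\beta[P]$ comes from $K_0(C_0(\R^d)\otimes\mc I\otimes\Cl)$. By the Bott isomorphism, $\beta[P]=\beta(y)$ for some $y$ in the image of $K_0(\mc I)$. As \eqref{eq:bott} is injective, $[P]=y$. Now apply Theorem~\ref{t:cancel} and Lemma~\ref{l:trivial}.
\end{proof}

\section{Hilbert--Schmidt Commutators}

Let $G=\sum_{i\ne j}|[H_i,H_j]|$. For a face $\sigma$, let $J(\sigma)$ be the set of coordinates that are constant on $\sigma$. With any $\lambda\in\sigma$, put
$$D_\sigma=\sum_{i\in J(\sigma)}\gamma_i(H_i-\lambda_i),\qquad Q_\sigma=\sum_{i\in J(\sigma)}(H_i-\lambda_i)^2 .$$

If $D$ is bounded, self-adjoint and injective, and $R=R(s)=(D+is)^{-1}$, then
\begin{equation}\label{eq:sgn}
\sgn D=\frac1\pi\int R\,ds,\qquad\{\sgn D,B\}=\frac1\pi\int R\{D,B\}R^*\,ds .
\end{equation}
Such integrals always mean strong limits of the integrals over $\ve<|s|<1/\ve$, and these truncations are uniformly bounded. The second formula follows from the first because $R\{D,B\}R^*=RB+BR^*$.

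\begin{lemma}\label{l:pos}
Suppose that $Q_\sigma$ is injective and $G\le Q_\sigma$ for every face $\sigma\subset Z_k$. Then $D_\sigma^2\ge Q_\sigma/2$, and the operators $S_\sigma=\sgn D_\sigma$ are odd self-adjoint unitaries. They satisfy $\{S_\sigma,S_\tau\}\ge0$ for $\tau\subset\sigma$, and $\{S_\sigma,D_\lambda\}\ge0$ for $\lambda\in\sigma$.
\end{lemma}

\begin{proof}
Each of $2D_\sigma^2$, $\{D_\sigma,D_\tau\}$ and $\{D_\sigma,D_\lambda\}$ equals $2Q_\sigma$ plus a sum of terms $\gamma_i\gamma_j[H_i,H_j]$, over distinct ordered pairs with $i\ne j$. Such a term is self-adjoint with absolute value $|[H_i,H_j]|$. So all three operators are at least $2Q_\sigma-G\ge Q_\sigma$. By \eqref{eq:sgn}, an anticommutator stays positive when an injective entry is replaced by its sign.
\end{proof}

The hypothesis will be arranged by translating $H$. The tool is a form of the diamagnetic inequality.

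\begin{lemma}\label{l:heat}
For any $k$-tuple $H$ and $\lambda\in\R^k$, let $Q_\lambda=\sum_i(H_i-\lambda_i)^2$. Then $Q_\lambda$ is injective for almost every $\lambda$. For every nonincreasing $f\colon[0,\infty)\to[0,\infty]$ and every unit vector $\xi$,
$$\int_{\R^k}\langle f(Q_\lambda)\xi,\xi\rangle\,d\lambda\le C_k\int_{\R^k}f(|\lambda|^2)\,d\lambda ,$$
where $|\lambda|$ is the Euclidean norm.
\end{lemma}

\begin{proof}
By the Lie product formula, $e^{-tQ_\lambda}$ is the limit of the contractions
$$T_N(\lambda)=\Big(\prod_je^{-t(H_j-\lambda_j)^2/N}\Big)^N .$$
Write each factor as the mean of $e^{i\omega(H_j-\lambda_j)}$ over an independent centered Gaussian $\omega$ of variance $2t/N$. Then $T_N(\lambda)$ is the mean of $e^{-i\lambda\cdot\Xi}U$, where $U$ is a random unitary not depending on $\lambda$, and $\Xi$ is Gaussian with covariance $2t$. The Fourier transform of $e^{-\ve|\lambda|^2}$ is positive, so
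$$\Big\|\int e^{-\ve|\lambda|^2}T_N(\lambda)\,d\lambda\Big\|\le\E\int e^{-\ve|\lambda|^2-i\lambda\cdot\Xi}\,d\lambda=\int e^{-(\ve+t)|\lambda|^2}d\lambda .$$
Letting $N\to\infty$ and then $\ve\to0$ gives $\int e^{-tQ_\lambda}d\lambda\le(\pi/t)^{k/2}$. With $t=1/r$ we get $\int1_{[0,r]}(Q_\lambda)\,d\lambda\le e(\pi r)^{k/2}$. The inequality for $f$ follows by integrating over its level sets. For injectivity, let $r\to0$ and test on a countable dense set of vectors.
\end{proof}

For a compact $B\ge0$, we read $\tr(Bf(Q))$ as a sum of quadratic forms over an eigenbasis of $B$. It may be infinite.

\begin{propo}\label{p:real}
Let $\F=\R$. If $\delta_2(H)$ is small enough in terms of $d$, then some translate $H-v$, $v\in\R^d$, has a system of masses with constant $0$.
\end{propo}

\begin{proof}
Fix a set $J$ of four indices. For $\lambda\in\R^J$ let $Q=\sum_{i\in J}(H_i-\lambda_i)^2$. With $E_t=1_{(t,\infty)}(G)$, put
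$$\Phi_J(\lambda)=\int_0^\infty\tr\big(E_t\,Q^{-1}1_{[0,4t]}(Q)\big)\,dt .$$
When $Q$ is injective, the Cauchy--Schwarz inequality gives
\begin{align*}
\langle G\psi,\psi\rangle=\int_0^\infty\|E_t\psi\|^2dt
&\le2\int_0^\infty\|1_{(4t,\infty)}(Q)\psi\|^2dt+2\int_0^\infty\|E_t1_{[0,4t]}(Q)\psi\|^2dt\\
&\le\big(\tfrac12+2\Phi_J(\lambda)\big)\langle Q\psi,\psi\rangle .
\end{align*}
By Lemma~\ref{l:heat} with $k=4$,
$$\int_{\R^J}\Phi_J\le C\int_0^\infty t\,\tr E_t\,dt\le C\|G\|_2^2 .$$
Hence the mean of $\sum_J\sum_{x\in\Z^J}\Phi_J(v_J+x)$ over $v\in[0,1)^d$ is at most $C\delta_2(H)^2$. If this is less than $1/4$, we can choose $v$ so that all the terms are at most $1/4$ and all the corresponding $Q$ are injective. For $H-v$, the hypothesis of Lemma~\ref{l:pos} then holds on faces of codimension $4$. It holds on their subfaces too, since $Q_\tau\ge Q_\sigma$ for $\tau\subset\sigma$.
\end{proof}

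\section{Trace Class Commutators}

Over $\C$ and $\Ham$ we need masses on faces of codimension $2$. The argument above fails there, since $|\lambda|^{-2}$ is not locally integrable in the plane. We will instead build the mass on such a face from the masses on its boundary.

\begin{propo}\label{p:trace}
Let $\F=\C$ or $\Ham$. If $\delta_1(H)$ is small enough in terms of $d$, then some translate of $H$ has a system of masses with constant $C$.
\end{propo}

We begin with a lemma on spectral cuts.

\begin{lemma}\label{l:cut}
Let $A,B$ be bounded self-adjoint operators and $\alpha>0$. For all real $t$ outside a set of measure $C\|[A,B]\|_1/\alpha$, the operator $A-t$ is injective and $\|[\sgn(A-t),B]\|\le\alpha$.
\end{lemma}

\begin{proof}
The measure $\mu(Y)=\tr(|[A,B]|\,1_Y(A))$ has mass $\|[A,B]\|_1$. Let $\theta>0$. By the Hardy--Littlewood maximal inequality, outside a set of measure $C\|[A,B]\|_1/\theta$ we have $\mu([t-r,t+r])\le\theta r$ for all $r>0$. We also discard the countably many eigenvalues of $A$.

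For $j\in\Z$ let $E_j^\pm$ be the spectral projection for $2^j\le\pm(A-t)<2^{j+1}$. The operator $E_j^+BE_l^-$ solves a Sylvester equation whose two spectra lie on opposite sides of a gap of length $2^j+2^l$. As $[A,B]$ is normal,
$$\|E_j^+BE_l^-\|\le\frac{\|E_j^+[A,B]E_l^-\|}{2^j+2^l}\le\frac{2\theta\,2^{(j+l)/2}}{2^j+2^l}\le2\theta\,2^{-|j-l|/2}.$$
The Schur test gives $\|[\sgn(A-t),B]\|\le C\theta$. Take $\theta=\alpha/C$.
\end{proof}

Let $\eta=\tr G$, which we assume small, and let $g=G^{1/2}$. The function $|\lambda|^{-5/2}$ is locally integrable in dimensions $k\ge3$. Apply Lemma~\ref{l:heat} with $f(x)=x^{-5/4}1_{[0,1]}(x)$, and average over translations as in Proposition~\ref{p:real}. After translating $H$, we may assume that for all faces $\tau\subset Z_3$ the operator $Q_\tau$ is injective and
\begin{equation}\label{eq:good}
\tr\big(G(1+Q_\tau^{-5/4})\big)\le C\eta .
\end{equation}
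In particular $\|Q_\tau^{-1/2}g\|^2\le C\eta$, so $G\le Q_\tau$. Lemma~\ref{l:pos} now provides the masses $S_\tau=\sgn D_\tau$ on $Z_3$.

Each $[H_i,H_j]$ is normal with absolute value at most $G$, so it has the form $gWg$ with $\|W\|\le1$. Below, $W$ stands for any operator of norm at most $C$. For instance, $D_\tau^2=Q_\tau+gWg$.

We also use a second copy of $\Cl$, commuting with the first, and mark with a prime the operators formed with it. For faces $\tau,\upsilon\subset Z_3$ and nonzero $s,s'$, write
$$R=(D_\tau+is)^{-1},\qquad R'=(D'_\upsilon+is')^{-1}.$$
Taking adjoints just changes the signs of $s$ and $s'$. Since $[H_j,D_\tau]$ and $[D_\tau,D'_\upsilon]$ have the form $gWg$,
\begin{equation}\label{eq:comm}
[H_j,R]=RgWgR,\qquad[R,R']=RR'gWgR'R=R'RgWgRR' .
\end{equation}
Let $h=\min(|s|^{-3/4},s^{-2})$, an integrable function of $s$, and let $h'$ be the same function of $s'$.

\begin{lemma}\label{l:res}
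We have
\begin{enumerate}
\item $\|Rg\|_2^2\le C\eta/(1+s^2)$;
\item $\|(Q_\tau+s^2)^{-1}g\|_2+\|R^*Rg\|_2\le C\eta^{1/2}h$;
\item $\|RR'g\|_2^2+\|R'Rg\|_2^2\le C\eta\,hh'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $R^*R\le2(Q_\tau+s^2)^{-1}$ and \eqref{eq:good}. For (2), use \eqref{eq:good}, the bound $(x+s^2)^{-2}\le\min(x^{-5/4}|s|^{-3/2},s^{-4})$, and the resolvent identity
$$R^*Rg=(Q_\tau+s^2)^{-1}g\,(1-WgR^*Rg).$$

By \eqref{eq:comm}, $RR'g=R'Rg\,(1+O(\eta))$, so the two norms in (3) are comparable. By symmetry we may assume $h\le h'$. Put $N=\|RR'g\|_2$, which is finite. Moving $R^*R$ past $R'$ with \eqref{eq:comm} gives
\begin{align*}
N^2={}&\tr(gR'^*R'\cdot R^*Rg)+\tr\big(gR'^*R^*RR'g\cdot W\cdot gR'Rg\big)\\
&+\tr\big(gR'^*R^*\cdot R'gWgR'\cdot R^*Rg\big).
\end{align*}
By (1) and (2), $N^2\le C\eta hh'+C\eta N^2+C\eta^{3/2}hN$. For small $\eta$ this implies (3).
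\end{proof}

Now fix a face $\sigma$ of codimension $2$. To simplify notation assume $1\in J(\sigma)$, and let $X=H_1-\lambda_1$ for $\lambda\in\sigma$. Let $\mc E$ be the map taking the coefficient of $1\in\Cl$; it is the slice map of the normalized trace. For each proper face $\tau$ of $\sigma$, define the self-adjoint contractions
$$F_\tau=\tfrac12\{\gamma_1,S_\tau\}=\frac1\pi\int RXR^*\,ds,\qquad Y_\tau=\mc E(F_\tau)=\mc E(\gamma_1S_\tau).$$
The integral formula comes from \eqref{eq:sgn} and $\{\gamma_1,D_\tau\}=2X$. Since $X^2\le2D_\tau^2$, both $XR$ and $RX$ have norm at most $\sqrt2$.

\begin{lemma}\label{l:Y}
For proper faces $\tau,\upsilon$ of $\sigma$ and all $j$:
\begin{enumerate}
\item $[H_j,S_\tau]$, $[H_j,Y_\tau]$ and $[Y_\upsilon,S_\tau]$ have trace norm at most $C\eta$;
\item $F_\tau=Y_\tau+O(\eta)$;
\item $\{X,Y_\tau\}\ge-C\eta$ and $\{Y_\tau,Y_\upsilon\}\ge-C\eta$.
\end{enumerate}
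\end{lemma}

\begin{proof}
All estimates are uniform for the truncated integrals, and pass to strong limits.

(1) By \eqref{eq:comm} and Lemma~\ref{l:res},
$$\|[H_j,R]\|_1\le C\eta/(1+s^2),\qquad\|[R,R']\|_1\le C\eta\,hh' .$$
Integration bounds the trace norms of $[H_j,S_\tau]$ and $[S'_\upsilon,S_\tau]$ by $C\eta$. Now use $[H_j,Y_\tau]=\mc E(\gamma_1[H_j,S_\tau])$ and $[Y_\upsilon,S_\tau]=\mc E'(\gamma_1'[S'_\upsilon,S_\tau])$.

(2) The resolvent identity gives
$$R=(D_\tau-is)(Q_\tau+s^2)^{-1}-RgWg(Q_\tau+s^2)^{-1},$$
and the last term is $O(\eta h)$. So each truncated integral for $S_\tau$ has the form $D_\tau f(Q_\tau)+O(\eta)$. Its anticommutator with $\gamma_1$ is $2Xf(Q_\tau)+O(\eta)$, and $\mc E$ fixes $Xf(Q_\tau)$.

(3) We have $XRXR^*=RX^2R^*+[X,R]XR^*$. The first term is positive and the second is $O(\eta/(1+s^2))$. Hence $\{X,F_\tau\}\ge-C\eta$, and we apply $\mc E$.

For the second inequality, put $T_1=RXR'$ and $T_2=R'XR$. Then
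$$RXR^*\cdot R'XR'^*=T_1T_2^*+RX[R^*,R']XR'^*=T_1T_2^*+O(\eta hh').$$
Moreover
$$T_1-T_2=R[X,R']-R'[X,R]+[R,R']X .$$
By \eqref{eq:comm}, each of these three terms is $RR'g$ or $R'Rg$ times an operator of norm at most $C$. Thus $\|T_1-T_2\|^2\le C\eta hh'$, and
$$T_1T_2^*+T_2T_1^*\ge-(T_1-T_2)(T_1-T_2)^*\ge-C\eta hh' .$$
Integrating in $s$ and $s'$ gives $\{F_\tau,F'_\upsilon\}\ge-C\eta$. Apply $\mc E$ and $\mc E'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:trace}]
It remains to define $S_\sigma$ for $\sigma$ as above. Let
$$A=X+\sum_\tau Y_\tau,$$
summed over the fewer than $3^d$ proper faces of $\sigma$. By Lemma~\ref{l:Y}, the commutators of $A$ with the $H_j$ and these $S_\tau$ have trace norm at most $C\eta$, and
\begin{equation}\label{eq:AY}
\{A,Y_\tau\}\ge2Y_\tau^2-C\eta .
\end{equation}
Let $\alpha=\eta^{1/3}$. The exceptional sets in Lemma~\ref{l:cut} have total measure at most $C\alpha^2<2\alpha$. So there is $t\in[-\alpha,\alpha]$ such that $\Sigma=\sgn(A-t)$ is a self-adjoint unitary whose commutators with the $H_j$ and these $S_\tau$ have norm at most $\alpha$. Set $S_\sigma=\gamma_1\Sigma$. For any $T$,
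$$\{S_\sigma,T\}=\gamma_1[\Sigma,T]+\{\gamma_1,T\}\Sigma .$$

For $\lambda\in\sigma$ this gives $\{S_\sigma,D_\lambda\}=2X\Sigma+O(\alpha)=2|A-t|+O(1)$, which is condition (ii).

With Lemma~\ref{l:Y}(2), and after taking self-adjoint parts, it also gives
$$\{S_\sigma,S_\tau\}=\{\Sigma,Y_\tau\}+O(\alpha)=2E_+Y_\tau E_+-2E_-Y_\tau E_-+O(\alpha),$$
where $E_\pm=(1\pm\Sigma)/2$. Suppose $-z<0$ is in the spectrum of $\pm E_\pm Y_\tau E_\pm$, and test \eqref{eq:AY} on approximate eigenvectors in the range of $E_\pm$. This range is invariant under $A$, and $\pm A\ge-\alpha$ on it. We obtain $2z\alpha\ge2z^2-C\eta$, so $z\le C\alpha$. Therefore $\{S_\sigma,S_\tau\}\ge-C\alpha$, which is condition (i) when $\eta$ is small.
\end{proof}

\section{Small Approximate Representations of Spheres}

The examples are truncated weighted shifts, of the kind used in \cite{V} and \cite{Dav}. We detect them by a signature or a Pfaffian, as in \cite{Choi} and \cite{HL}. We give the details because the size of the matrices is the point.

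\begin{propo}\label{p:ex}
For all large $n$, there is a $(2p+1)$-tuple $H$ of contractions in $\M_n(\F)$ with
$$\delta_\infty(H)\le Cn^{-1/p},\qquad\Big\|\sum_jH_j^2-1\Big\|\le Cn^{-1/p},\qquad\dist(H)\ge1/6 .$$
\end{propo}

\begin{proof}
We first work over $\C$, with $p=1$ or $2$. Take orthonormal vectors $e_\alpha$, indexed by $\alpha\in\Z_{\ge0}^p$ of degree at most $N$. Let $\ell$ be the degree operator, and let $a_je_\alpha=\sqrt{\alpha_j}\,e_{\alpha-1_j}$. Define
$$w_j=H_{2j-1}+iH_{2j}=\frac2N\sqrt{N-\ell}\;a_j,\qquad H_{2p+1}=1-\frac{2\ell}N .$$
The $w_j$ commute with each other, $[H_{2p+1},w_j]=2w_j/N$, and
$$[w_j,w_k^*]=\frac4{N^2}\big((N-\ell)\delta_{jk}-a_k^*a_j\big),\qquad\sum_jw_j^*w_j=\frac{4\ell(N-\ell+1)}{N^2}.$$
So the commutators of the $H_j$, and $\sum_jH_j^2-1$, are $O(1/N)$.

On $\Lambda\C^p$, let $c_j^*$ be exterior multiplication by the $j$th basis vector. Put $\Gamma_{2j-1}=c_j^*+c_j$ and $\Gamma_{2j}=i(c_j^*-c_j)$, and let $\Gamma_{2p+1}$ be the parity operator. These are anticommuting self-adjoint unitaries, and
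$$T(H):=\sum_jH_j\otimes\Gamma_j=\sum_{j\le p}(w_j\otimes c_j^*+w_j^*\otimes c_j)+H_{2p+1}\otimes\Gamma_{2p+1}$$
satisfies $T(H)^2=1+O(1/N)$.

We claim that $T(H)$ has signature $2$ for large $N$. Let $m$ be the total degree, $\ell$ plus the exterior degree. Replacing $H_{2p+1}$ by $1-2m/N$ changes $T(H)$ by $O(1/N)$, and so preserves the signature. The sum over $j\le p$ preserves $m$ and anticommutes with $\Gamma_{2p+1}$. The part of total degree $m$ therefore contributes $\sgn(1-2m/N)\chi_m$, where $\chi_m$ is the trace of $\Gamma_{2p+1}$ on that part. For $m\le N$, the number $\chi_m$ is the coefficient of $x^m$ in $(1-x)^{-p}(1-x)^p=1$. The sum of all the $\chi_m$ is zero, so $\sum_{m>N}\chi_m=-1$. The signature is $1+1=2$.

For $\F=\C$ use this tuple with $p=1$. For $\F=\Ham$ regard the same matrices as quaternionic. For $\F=\R$ take $p=2$ and forget the complex structure. The resulting real tuple complexifies to $H\oplus\overline H$. The product $\Gamma_1\cdots\Gamma_5=\pm1$ is real and determines the representation, so $(\overline\Gamma_j)$ is unitarily equivalent to $(\Gamma_j)$. Hence $T(H\oplus\overline H)$ has signature $4$.

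In each case the size is at most $2(N+1)^p$. Take $N$ maximal with $2(N+1)^p\le n$. Add copies of the scalar tuple $(0,\dots,0,1)$ to reach size $n$, and rescale by a factor $1-O(1/N)$ to obtain contractions. The signature does not change.

Suppose that $K$ commutes and $\|H_j-K_j\|\le1/6$ for all $j$. Over $\R$ or $\C$, the matrix $T$ is invertible along the segment from $H$ to $K$ when $N$ is large. But $T(K)$ is a direct sum of matrices $\sum_j\lambda_j\Gamma_j$, which have signature zero. This is a contradiction.

Over $\Ham$, use instead the real skew-symmetric operator
$$L(H)\xi=H_1\xi\mathbf i+H_2\xi\mathbf j+H_3\xi\mathbf k$$
on $\Ham^n=\R^{4n}$. It is likewise invertible along the segment. The tuple $K$ is diagonalized by the connected group $Sp(n)$, and its joint eigenvalues lie in the connected set $\R^3\setminus\{0\}$. So the Pfaffians of $L(H)$ and $L(0,0,1)$ have the same sign. On the other hand, give $\Ham^n$ the complex structure of left multiplication by $\mathbf i$. On tuples with complex entries, one fixed complex unitary carries $L$ to $\pm iT$. Its Pfaffian is then $\det T$, up to a fixed sign. Now $T(H)$ has $n-1$ negative eigenvalues and $T(0,0,1)$ has $n$, which is again a contradiction.
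\end{proof}

\section{Almost Commuting Matrices}

We can now prove the results stated in Section~1.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We may assume $0<\delta_p(H)<\infty$. Rescale $H$ so that $\delta_p(H)$ equals a small constant depending only on $d$. Translation changes neither $\delta_p$ nor $\dist$. By Proposition~\ref{p:real} or~\ref{p:trace}, together with Theorem~\ref{t:mass}, we get $\dist(H)\le C$. Undoing the scaling gives the inequality.

For $d\ge2p+1$, append zeros to the tuples of Proposition~\ref{p:ex}. They satisfy $\dist(H)\ge1/6$ and $\delta_q(H)\le Cn^{1/q-1/p}$, which tends to zero when $q>p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lift}]
Let $Y\subset\R^d$ be nonempty and compact, and let $\phi$ be defined on $C(Y,\R)$. A lift of $\phi$ gives commuting representatives. Conversely, if $\delta_p(H^{(n)})\to0$, then Theorem~\ref{t:main} gives commuting representatives $K^{(n)}$. For every continuous $f\colon\R^d\to\R$, the sequence $f(K^{(n)})$ represents $\phi(f|_Y)$. Taking $f$ to be the distance to $Y$ shows that the joint eigenvalues of $K^{(n)}$ approach $Y$ uniformly. Moving each to a nearest point of $Y$ gives a unital lift. Since $\delta_p\le m(n)^{1/p}\delta_\infty$, this proves (1).

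For (2), take the tuples of Proposition~\ref{p:ex} of size $m(n)$, and append zeros to obtain $k+1$ matrices. Their classes in the quotient are commuting self-adjoint elements whose squares sum to $1$, so they define a unital $*$-homomorphism \eqref{eq:phi}. A lift would force $\dist(H^{(n)})\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:size}]
The upper bounds follow from Theorem~\ref{t:main}, from $\delta_p\le\max(1,n^{1/p-1/q})\delta_q$, and from $\dist(H)\le1$ for contractions. For large $n$, multiples of the tuples in Proposition~\ref{p:ex} give the lower bound in (1), and in (2) for $q\ge p$. In the remaining cases, use multiples of two anticommuting real symmetric $2\times2$ unitaries, padded with zeros. This tuple has $\delta_q\le4$, and its distance is bounded below because contractions satisfy $\delta_\infty\le4\dist+2\dist^2$.
\end{proof}

\begin{thebibliography}{99}

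\bibitem{BK} M. Bansil and I. Kachkovskiy, \emph{On almost commuting matrices with respect to the normalized Hilbert--Schmidt norm}, arXiv:2608.31000.

\bibitem{BLR} J. L. Boersema, T. A. Loring and E. Ruiz, \emph{Pictures of $KK$-theory for real $C^*$-algebras and almost commuting matrices}, Banach J. Math. Anal. \textbf{10} (2016), 27--47; arXiv:1210.3133.

\bibitem{Choi} M. D. Choi, \emph{Almost commuting matrices need not be nearly commuting}, Proc. Amer. Math. Soc. \textbf{102} (1988), 529--533.

\bibitem{Cw} M. Cwikel, \emph{Weak type estimates for singular values and the number of bound states of Schr\"odinger operators}, Ann. of Math. \textbf{106} (1977), 93--100.

\bibitem{Dav} K. R. Davidson, \emph{Almost commuting Hermitian matrices}, Math. Scand. \textbf{56} (1985), 222--240.

\bibitem{DV} R. G. Douglas and D. Voiculescu, \emph{On the smoothness of sphere extensions}, J. Operator Theory \textbf{6} (1981), 103--111.

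\bibitem{ES} D. Enders and T. Shulman, \emph{Almost commuting matrices, cohomology, and dimension}, arXiv:1902.10451.

\bibitem{FF} H. Federer and W. H. Fleming, \emph{Normal and integral currents}, Ann. of Math. \textbf{72} (1960), 458--520.

\bibitem{Fr} R. L. Frank, \emph{Cwikel's theorem and the CLR inequality}, J. Spectr. Theory \textbf{4} (2014), 1--21.

\bibitem{GL} G. Gong and H. Lin, \emph{Almost multiplicative morphisms and almost commuting matrices}, J. Operator Theory \textbf{40} (1998), 217--275.

\bibitem{Ha} M. B. Hastings, \emph{Making almost commuting matrices commute}, Comm. Math. Phys. \textbf{291} (2009), 321--345.

\bibitem{HL} M. B. Hastings and T. A. Loring, \emph{Almost commuting matrices, localized Wannier functions, and the quantum Hall effect}, J. Math. Phys. \textbf{51} (2010), 015214.

\bibitem{KS} I. Kachkovskiy and Y. Safarov, \emph{Distance to normal elements in $C^*$-algebras of real rank zero}, J. Amer. Math. Soc. \textbf{29} (2016), 61--80.

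\bibitem{K80} G. G. Kasparov, \emph{The operator $K$-functor and extensions of $C^*$-algebras}, Math. USSR-Izv. \textbf{16} (1981), 513--572.

\bibitem{K88} G. G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. \textbf{91} (1988), 147--201.

\bibitem{Ki} A. Kitaev, \emph{Periodic table for topological insulators and superconductors}, AIP Conf. Proc. \textbf{1134} (2009), 22--30.

\bibitem{Lin} H. Lin, \emph{Almost commuting selfadjoint matrices and applications}, Fields Inst. Commun. \textbf{13} (1997), 193--233.

\bibitem{Lo} T. A. Loring, \emph{$K$-theory and pseudospectra for topological insulators}, Ann. Physics \textbf{356} (2015), 383--416.

\bibitem{LS} T. A. Loring and A. P. W. S{\o}rensen, \emph{Almost commuting self-adjoint matrices: the real and self-dual cases}, Rev. Math. Phys. \textbf{28} (2016), 1650017.

\bibitem{LT} M. Ludewig and G. C. Thiang, \emph{Large-scale geometry obstructs localization}, arXiv:2204.12895.

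\bibitem{PS} C. Pearcy and A. Shields, \emph{Almost commuting matrices}, J. Funct. Anal. \textbf{33} (1979), 332--338.

\bibitem{Sch} T. Schick, \emph{Real versus complex $K$-theory using Kasparov's bivariant $KK$-theory}, Algebr. Geom. Topol. \textbf{4} (2004), 333--346.

\bibitem{V} D. Voiculescu, \emph{Remarks on the singular extension in the $C^*$-algebra of the Heisenberg group}, J. Operator Theory \textbf{5} (1981), 147--170.

\end{thebibliography}

\end{document}
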